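\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cZ}{\mathcal{Z}}

\title{Optimal Row Sampling for Quantile Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $O(d/(\tau\eps^2))$ reweighted rows of a matrix with $d$ columns preserve the quantile loss with slopes $1$ and $-\tau$ up to a factor of $1\pm\eps$. This is optimal up to a constant unless $d$ is very small. We also give two algorithms. The first is Lewis weights sampling, which runs in input-sparsity time and loses a single logarithmic factor. The second runs in polynomial time and loses a factor of $\log^3(2/\tau)$, so its output has optimal size for every fixed quantile. For $\tau=1$ it constructs, in polynomial time, the $\ell_1$ sparsifiers with $O(d/\eps^2)$ rows whose existence was proved by Reis and Rothvoss. As an application, every $\alpha$-balanced directed graph on $n$ vertices has a cut sparsifier with $O(\alpha n/\eps^2)$ edges.
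\end{abstract}

\section{Introduction}
A regression problem with many more observations than variables can often be replaced by a much smaller one. Given $A\in\RR^{n\times d}$ and a loss $\phi$, one looks for a matrix $\wt A$, whose rows are positive multiples of a few rows of $A$, such that
\[
(1-\eps)\phi(Ax)\le\phi(\wt Ax)\le(1+\eps)\phi(Ax)\qquad\text{for all }x\in\RR^d .
\]
We call $\wt A$ an \emph{$\eps$-sparsifier} of $A$ for $\phi$.

For the $\ell_2$ norm, $O(d/\eps^2)$ rows suffice and can be found in polynomial time~\cite{BSS}. For the $\ell_1$ norm, sampling by Lewis weights gives $O(d\log d/\eps^2)$ rows~\cite{Tal,CP}. Reis and Rothvoss~\cite{RR} recently removed the logarithm. Dai and Kosov~\cite{DK} obtained $O(d\eps^{-2}\log^3(2/\eps))$ rows by a different method that covers all $\ell_p$ norms with $1\le p\le2$. The construction of~\cite{RR} takes exponential time, and a polynomial-time construction is recorded as open in~\cite{ERRS}, even for constant $\eps$.

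Quantile regression uses an asymmetric loss. After normalization, it is $\rho_\tau(y)=\sum_i\rho_\tau(y_i)$, where $\tau\in(0,1]$ and
\[
\rho_\tau(t)=\max\{t,-\tau t\}.
\]
The median corresponds to $\tau=1$ and extreme quantiles to small $\tau$. Yang, Meng and Mahoney~\cite{YMM} gave sparsifiers with $\wt O(d^3/(\tau\eps^2))$ rows. Li, Wang, Yang and Zhang~\cite[Theorem 1.1]{LWYZ} obtained $\wt O(d/(\tau^2\eps^2))$ rows in $\wt O(\nnz(A)+d^\omega)$ time.\footnote{Here $\nnz(A)$ counts the non-zero entries of $A$, $\omega$ is the exponent of matrix multiplication, and $\wt O$ hides polylogarithmic factors.} Later work treats the loss $\rho_0$ on matrices that satisfy $\|Ax\|_1\le\mu\rho_0(Ax)$ for all $x$. There Mai, Musco and Rao~\cite{MMR} obtained $\wt O(d\mu^2/\eps^2)$ rows, and Munteanu and Omlor~\cite{MO} made the dependence on $\mu$ linear. Applied to $A$ stacked on $-\tau A$, the latter result estimates $\rho_\tau(Ax)$ by a sum of
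\[
O\Big(\frac{d}{\tau\eps^2}\,\log^2d\,\log\frac{d}{\tau\eps}\Big)
\]
terms. This leaves open what the exact bound is, and how closely an efficient algorithm can approach it.

\paragraph{Our Contributions.}
Our first result gives the exact bound. Throughout, $\tau\in(0,1]$, $\eps\in(0,1)$, and sparsifiers are for $\rho_\tau$ unless we say otherwise.

\begin{theorem}\label{thm:size}
\begin{enumerate}[label=(\roman*)]
\item Every $A\in\RR^{n\times d}$ has an $\eps$-sparsifier with $O(d/(\tau\eps^2))$ rows.
\item For every $\beta>0$ there is $c_\beta>0$ such that, if $\eps\le c_\beta$ and $d\ge c_\beta^{-1}(\eps^{-\beta}+\log(2/\tau))$, then some matrix with $d$ columns has no $\eps$-sparsifier with fewer than $c_\beta d/(\tau\eps^2)$ rows.
\end{enumerate}
\end{theorem}

The proof of (i) uses linear programs with exponentially many constraints. Our second result gives efficient algorithms.

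\begin{theorem}\label{thm:alg}
There are randomized algorithms that, given $A\in\RR^{n\times d}$, $\tau$ and $\eps$, find an $\eps$-sparsifier with
\begin{enumerate}[label=(\roman*)]
\item $O\big(\frac{d}{\tau\eps^2}\log\frac{2d}{\tau}\big)$ rows, in $\wt O(\nnz(A)+d^\omega)$ time, with probability $1-1/\poly(d)$;
\item $O\big(\frac{d}{\tau\eps^2}\log^3\frac2\tau\big)$ rows, in $\wt O(\nnz(A))+\poly(d/(\tau\eps))$ time, with probability at least $0.9$.
\end{enumerate}
\end{theorem}

Part (i) saves a factor of $1/\tau$ over~\cite{LWYZ} with the same sampling scheme and running time, and a factor of $\log^2d$ over~\cite{MO}. Part (ii) gives the optimal $O(d/\eps^2)$ rows for every fixed quantile, and its case $\tau=1$ makes the theorem of~\cite{RR} algorithmic. We have not been able to remove the factor $\log^3(2/\tau)$ in polynomial time.

\paragraph{Quantile Regression.}
To minimize $\rho_\tau(Ax-b)$, sparsify $[A\ b]$ and solve the smaller problem. Any minimizer of it is within a factor of $(1+\eps)/(1-\eps)$ of the original optimum. By Theorem~\ref{thm:alg}(i), the smaller problem has $\wt O(d/(\tau\eps^2))$ rows and is found in input-sparsity time.

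\paragraph{Balanced Directed Graph Sparsification.}
For $\alpha$-balanced graphs on $n$ vertices, \cite{LWYZ} gives sparsifiers with $\wt O(\alpha^2n/\eps^2)$ edges, and Cen, Cheng, Panigrahi and Sun~\cite{CCPS} give cut sparsifiers with $\wt O(\alpha n/\eps^2)$ edges. We obtain $O(\alpha n/\eps^2)$ edges (Corollary~\ref{cor:graph}).

\paragraph{Techniques.}
Theorem~\ref{thm:size}(i) builds on the idea of Reis and Rothvoss~\cite{RR} of applying hypercontractivity to the volume of a Minkowski difference of zonotopes. Their body is symmetric, so it contains the origin once it is non-empty. Ours need not. We replace volume by a measure that penalizes distance from the origin, and pay for this with a small drift in the signs. The same device with a Gaussian measure gives Theorem~\ref{thm:alg}(i).

For Theorem~\ref{thm:alg}(ii) we take from Dai and Kosov~\cite{DK} the idea of approximating bounded functions of $Ax$ by local pieces, using squared matrix entries and repeated rounding of odd integer coefficients. Their argument relies on a Kadison--Singer type selection theorem and the local lemma. We instead generate the pieces by an efficient branching process, whose analysis loses no factor depending on $\eps$, and we use a coarse sparsifier as the coordinate system for a fine one. As in~\cite{HSS}, only polynomially many constraints are enforced, and the others hold with high probability.

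\paragraph{Organization.}
Section~\ref{sec:pre} fixes notation. Section~\ref{sec:lewis} analyzes Lewis weights sampling, Section~\ref{sec:opt} gives the optimal size, and Section~\ref{sec:poly} gives the polynomial-time algorithm. Section~\ref{sec:graph} treats graphs and Section~\ref{sec:conc} lists open problems. Appendix~\ref{app:back} states the known tools we use, and Appendix~\ref{app:proofs} contains all proofs not given in full in the text.

\section{Preliminaries}\label{sec:pre}

\paragraph{Notations.}
We write $A_i$ for the $i$-th row of $A$, $A_S$ for the submatrix with rows in $S$, and $t_+=\max\{t,0\}$. Applied to a vector, $\rho_\tau$ denotes the sum over the entries; every other scalar function acts entrywise. The notation $a\lesssim b$ means $a\le Cb$ for an absolute constant $C$. A \emph{geometric} random variable equals $k\ge1$ with probability $2^{-k}$. A number is \emph{dyadic} if it equals $2^k$ for some $k\in\ZZ$. Running times count arithmetic operations.

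\paragraph{Lewis Weights.}
Zero rows may be ignored, and we may restrict $x$ to the row space. So let $A$ have rank $d$ and no zero rows. Its $\ell_1$ Lewis weights are the unique $w_i>0$ such that, after a linear change of variables,
\begin{equation}\label{eq:lewis}
\sum_i\frac{A_iA_i^\top}{w_i}=I\qquad\text{and}\qquad\|A_i\|_2=w_i .
\end{equation}
They sum to $d$. Numbers $\overline w_i\in[w_i,2w_i]$ can be computed in $\wt O(\nnz(A)+d^\omega)$ time with probability $1-1/\poly(d)$~\cite{CP}.

\paragraph{Partial Colorings.}
A \emph{partial coloring with error $\eta$} of $A\in\RR^{m\times d}$ is a vector $s\in[-1,1]^m$ with $\Omega(m)$ entries equal to $\pm1$ such that
\begin{equation}\label{eq:color}
\Big|\sum_is_i\rho_\tau(\ip{A_i}{x})\Big|\le\eta\,\rho_\tau(Ax)\qquad\text{for all }x .
\end{equation}
Negating $s$ if necessary, $\Omega(m)$ entries equal $-1$. Multiplying row $i$ by $1+s_i$ then deletes a constant fraction of the rows and changes the loss by a factor of $1\pm\eta$. We repeat this step in the standard way.

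\begin{lemma}\label{lem:iterate}
Fix $\kappa>0$. If each step on $m$ rows has error at most $(K/m)^\kappa$, and we stop once $m\le N=C_\kappa K\eps^{-1/\kappa}$, then every matrix produced is an $\eps$-sparsifier of the initial one.
\end{lemma}
\begin{proof}
The row counts decrease geometrically. Hence the errors sum to $O_\kappa((K/N)^\kappa)$, which is at most $\eps/2$ for large $C_\kappa$.
\end{proof}

\paragraph{A Convex Body.}
For a function $h:\RR^d\to\RR$, let
\[
W(h)=\{v\in\RR^d:\ip vx\le h(x)\text{ for all }x\}.
\]
This set is compact and convex, possibly empty, and it contains $0$ exactly when $h\ge0$. Write $r_a(x)=\rho_\tau(\ip ax)$.

\begin{lemma}\label{lem:line}
Suppose that $v+\alpha a$ and $v+\beta a$ lie in $W(h)$. For every $t\in\RR$ and every $u$ with $\alpha-\tau t\le u\le\beta+t$, we have $v+ua\in W(h+tr_a)$.
\end{lemma}
\begin{proof}
If $\ip ax\ge0$, then $\ip{v+ua}x\le\ip{v+\beta a}x+tr_a(x)$. Otherwise $\ip{v+ua}x\le\ip{v+\alpha a}x+tr_a(x)$.
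\end{proof}

So if a line parallel to $a$ meets $W(h)$ in the interval $[\alpha,\beta]$ and carries a density $\varphi$, then $W(h+tr_a)$ has mass at least $\int_{\alpha-\tau t}^{\beta+t}\varphi$ on that line. This remains true when the limits cross, because the integral is then non-positive.

\section{A Sharper Analysis of Lewis Weights Sampling}\label{sec:lewis}

\begin{theorem}\label{thm:lewis}
Let $A\in\RR^{n\times d}$ have $\ell_1$ Lewis weights $w_i$, and let $\delta\in(0,1)$. Suppose that $N=\sum_ip_i$ is an integer and
\[
p_i\ge\frac{C\,w_i}{\tau\eps^2}\log\frac{2d}{\tau\delta}\qquad\text{for all }i,
\]
where $C$ is a large absolute constant. Draw the $N$ rows of $\wt A$ independently, each equal to $A_i/p_i$ with probability $p_i/N$. Then $\wt A$ is an $\eps$-sparsifier with probability at least $1-\delta$.
\end{theorem}

The proof is in Appendix~\ref{app:lewis}; here is the idea. We start from the body $W(h)$ with $h(x)$ of order $\eps\tau\|Ax\|_1$, and from a Gaussian measure that is almost entirely inside it. We add the sampled terms to $h$ one at a time, with coefficients $\pm1+\Theta(\eps)$. By Lemma~\ref{lem:line}, the drift keeps the expected measure close to $1$, so the final body is likely to contain $0$. The drift costs $\eps$ times the quantile loss, and not $\eps$ times the $\ell_1$ norm. This is where the factor $1/\tau$ is saved.

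Theorem~\ref{thm:alg}(i) follows by taking $p_i$ proportional to $\overline w_i$ and $\delta=1/\poly(d)$, and returning $A$ itself if $N\ge n$.

\section{Sparsifiers of Optimal Size}\label{sec:opt}

For $A\in\RR^{m\times d}$, let $\mathcal C(A)\subseteq\RR^m_{\ge0}$ be the convex cone generated by the vectors $(\rho_\tau(\ip{A_i}x))_{i\in[m]}$, $x\in\RR^d$. Let $\mathcal T(A)=\mathcal C(A)\cap[0,1]^m$. The main step shows that this set has the width one would expect from a cone of dimension $d/\tau$.

\begin{lemma}\label{lem:width}
For uniform $\sigma\in\{\pm1\}^m$, we have $\E\sup_{u\in\mathcal T(A)}\ip\sigma u\le7\sqrt{md/\tau}$.
\end{lemma}

We then maximize a random linear function over the vectors that satisfy~\eqref{eq:color}, as Eldan and Singh~\cite{ES} do for general convex bodies. Duality and Lemma~\ref{lem:width} show that many coordinates of the maximizer are $\pm1$.

\begin{lemma}\label{lem:lp}
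Every $A\in\RR^{m\times d}$ has a partial coloring with error $O(\sqrt{d/(\tau m)})$.
\end{lemma}

Theorem~\ref{thm:size}(i) follows from Lemma~\ref{lem:iterate} with $\kappa=1/2$ and $K=O(d/\tau)$. For part (ii) we take $1/\tau$ copies of a hard instance and add $O(\log(2/\tau))$ columns that let a query isolate any one copy. See Appendices~\ref{app:width}--\ref{app:lower}.

\section{A Polynomial-Time Algorithm}\label{sec:poly}

In this section $H\in\RR^{m\times p}$ is a matrix with columns $H^1,\dots,H^p$, and $L>0$ is a number, such that
\begin{equation}\label{eq:H}
\|H_i\|_2\le1\ \text{ for all }i,\qquad\|H\|_{\mathrm{op}}^2\le L .
\end{equation}
For $z\in\RR^m$ write $\int z=\frac1L\sum_iz_i$, and for $S\subseteq[m]$ write $\mu(S)=|S|/L$. Thus $\int(Hc)^2\le\|c\|_2^2$. The \emph{profile} of $z$ is the vector $\pi_z=\min\{z^2,1\}$. To \emph{threshold $z$ at $\eta$} is to replace its entries of absolute value at most $\eta$ by $0$. Finally, let $f_t(y)=\min\{(y-t)_+,t\}$, so that $y_+=\sum_{t\text{ dyadic}}f_t(y)$.

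Algorithm~\ref{alg:sample} generates a random test vector near a given row. Algorithm~\ref{alg:color} finds a coloring that has small inner product with the frequent test vectors.

\begin{algorithm}[ht]
\caption{$\textsc{Sample}(i)$, for a row $i\in[m]$}\label{alg:sample}
\begin{algorithmic}[1]
\STATE Perform step 2, 3 or 4, with probabilities $\frac12,\frac14,\frac14$.
\STATE \emph{Column.} Return each of $\pm H^j$ with probability $H_{ij}^2/2$, and $0$ with the remaining probability.
\STATE \emph{Map.} Draw a geometric $k$ and let $z=\textsc{Sample}(i)$. Return a uniformly random one of: $2z$, $-z$, $z$ thresholded at $2^{-k}$, and $f_{2^k}(\lfloor z\rfloor)$.
\STATE \emph{Grow.} Draw geometric $Q$ and $k$. Grow a tree whose root is born at row $i$. A node born at row $i'$ gets the label $(z,\nu)$, where $z=\textsc{Sample}(i')$ and $\nu$ is geometric. For each row $i''$, it has a Poisson number of children born at $i''$, with mean $2^{-k}\nu\pi_z(i'')/L$. If more than $Q$ nodes would be needed, return $0$. Otherwise return the sum of $\nu z$ over the nodes.
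\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Coloring the rows of $H$}\label{alg:color}
\begin{algorithmic}[1]
\STATE Run $\textsc{Sample}$ at $m^5$ independent uniform rows. Let $\widehat P(z)$ be the fraction of runs that return $z$.
\STATE For each non-zero $z\in\ZZ^m$ that was returned, set $\lambda_z=\big(C_0+2(\ln\frac1{m\widehat P(z)})_+\big)^{1/2}$, where $C_0$ is a large constant. Let $K=\{s:|\ip sz|\le\lceil\lambda_z\|z\|_2\rceil\text{ for all these }z\}$.
\STATE Draw $g\sim N(0,I_m)$ and return the point $s$ of $K\cap[-1,1]^m$ nearest to $g$.
\end{algorithmic}
\end{algorithm}

All random choices are independent. Each call of $\textsc{Sample}$ first draws an upper bound ($0$, $1$ or $Q$) on its number of direct recursive calls, and this bound has mean $3/4$. So a run makes at most $4$ calls in expectation, and its output has a well-defined discrete distribution.

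The \emph{cost} $\ell(z)$ of a vector $z$ is the least $\ell\in[1,\infty]$ such that
\[
\Pr[\textsc{Sample}(i)=z]\ge e^{-\ell}\,\pi_z(i)\qquad\text{for all }i .
\]
The cost of a list of vectors is the sum of their costs. The vectors $\pm H^j$ have cost $O(1)$. Each map in step 3 multiplies the profile by at most $4$. Hence the first two maps add $O(1)$ to the cost of a vector, and the last two add $O(k)$.

\begin{lemma}\label{lem:color}
With probability $1-O(1/m)$, Algorithm~\ref{alg:color} finishes in $\poly(m,p)$ time, its output $s$ has $\Omega(m)$ entries equal to $\pm1$, and
\begin{equation}\label{eq:test}
|\ip sz|\lesssim\|z\|_2\sqrt{\ell(z)}\qquad\text{for all }z\in\ZZ^m .
\end{equation}
\end{lemma}

The rest of the analysis writes $(Hc)_+$ as a combination of cheap integer vectors. The first tool merges overlapping vectors at a small additive cost.

\begin{lemma}\label{lem:merge}
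Let $z_1,\dots,z_q\in\RR^m$ and let $\delta\le1/2$ be dyadic. There is a partition of $[q]$ into groups $I$, depending only on $\delta$ and the profiles, such that
\[
\sum_{\substack{a<b\\\text{in different groups}}}\int\pi_{z_a}\pi_{z_b}\le\delta q,
\]
and the group sums $z_I=\sum_{a\in I}z_a$ satisfy
\[
\sum_I\ell(z_I)\le\sum_a\ell(z_a)+\delta\sum_a\int\pi_{z_a}+O\Big(q\log\frac1\delta\Big).
\]
\end{lemma}

The second tool splits a rounded version of $Hc$ into cheap vectors with almost disjoint supports. Given $c\in\RR^p$ and a dyadic $\gamma\le1/16$, let $\bar c$ be $c$ thresholded at $\gamma$. Obtain $\hat c\in\ZZ^p$ by rounding the entries of $\bar c$ independently to adjacent integers, with $\E\hat c=\bar c$. Put
\[
\Delta(c,\gamma)=\|c-\bar c\|_2^2,\qquad
\Lambda(c,\gamma)=\Delta(c,\gamma)+\sum_j\min\{|\bar c_j|,|\bar c_j|^{1/2}\}+\int\min\{|Hc|^2,|Hc|^{1/2}\}.
\]

\begin{lemma}\label{lem:local}
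Let $\Lambda=\Lambda(c,\gamma)$. There are a random finite list $\cZ$ of vectors and a random set $X\subseteq[m]$, defined jointly with $\hat c$, with the following properties. Let $\chi(i)$ count the members of $\cZ$ that are non-zero at row $i$. Outside $X$ we have $\chi\le1$ and $|H\hat c-\sum_{z\in\cZ}z|\le1$. Moreover,
\[
\E|\cZ|\lesssim\Lambda,\qquad\E\ell(\cZ)\lesssim\Lambda\log\frac1\gamma,\qquad\E\int\chi\lesssim\frac\Lambda{\gamma^2},\qquad\E\int\one_X(1+\chi)^2\lesssim\gamma\Lambda .
\]
\end{lemma}

Chaining these approximations gives the guarantee of the algorithm.

\begin{theorem}\label{thm:relu}
If $s$ satisfies~\eqref{eq:test}, then for all $c\in\RR^p$ and $\theta\in(0,1]$,
\[
|\ip s{(Hc)_+}|\lesssim\sqrt{\frac{\log^3(2/\theta)}{\theta L}}\;\Big(\|(Hc)_+\|_1+\theta\|Hc\|_1+\theta L\|c\|_1\Big).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:alg}(ii)]
By Theorem~\ref{thm:lewis}, after dividing $\eps$ by $3$ we may assume that $A$ has $\poly(d/(\tau\eps))$ rows and that $\eps\le1/2$. We apply Lemma~\ref{lem:iterate} twice, each time starting from $A$. Let $A'$ be the current matrix and $m$ its number of rows. In each step we choose a set $S$ of at least $m/2$ rows, color it with Algorithm~\ref{alg:color}, and put $s_i=0$ for $i\notin S$.

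\emph{A coarse $\ell_1$ sparsifier.} Let $\Pi$ be the orthogonal projection onto the column space of $A'$. Let $L=m/(2d)\ge1$ and $S=\{i:\Pi_{ii}\le1/L\}$. Then $|S|\ge m/2$, and $H=\sqrt L\,\Pi_S$ satisfies~\eqref{eq:H}. For $c=\pm A'x/\sqrt L$ we have $Hc=\pm A'_Sx$. Theorem~\ref{thm:relu} with $\theta=L^{-1/2}$ shows that $s$ is a partial coloring for the $\ell_1$ norm with error $O(L^{-1/5})$. Lemma~\ref{lem:iterate} thus gives a matrix $B$ with $p=O(d)$ rows and
\[
\tfrac12\|Ax\|_1\le\|Bx\|_1\le\tfrac32\|Ax\|_1\qquad\text{for all }x.
\]

\emph{The final sparsifier.} Now $A'$ is an $\eps$-sparsifier of $A$ for $\rho_\tau$. Since $\rho_\tau(y)+\rho_\tau(-y)=(1+\tau)\|y\|_1$, the norms $\|A'x\|_1$ and $\|Bx\|_1$ are within a factor of $3$. Let $F=A'B^\dagger$, where $B^\dagger$ is the pseudoinverse. Then $A'=FB$, and $\|Fc\|_1\le3\|BB^\dagger c\|_1\le3\sqrt p\,\|c\|_2$. By duality, $\|F^\top\sigma\|_2^2\le9p$ for all sign vectors $\sigma$.

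We select rows by factorization, as in~\cite{Tropp}. Lemma~\ref{lem:groth} finds a diagonal $D\succeq FF^\top$ with $\tr D\le15p$. Put $L=m/(60p)$. At least $3m/4$ rows have $D_{ii}\le1/L$. They form a submatrix of $F$ with squared operator norm at most $1/L$, and hence with squared Frobenius norm at most $p/L$. All but at most $m/4$ of them have squared length at most $4p/(Lm)\le L^{-2}$. Let $S$ consist of these rows. Then $H=LF_S$ satisfies~\eqref{eq:H}.

Apply Theorem~\ref{thm:relu} with $c=\pm Bx/L$ and $\theta=\tau$. Again $Hc=\pm A'_Sx$, and the last factor in the bound is $O(\rho_\tau(\pm A'x))$. Since $\rho_\tau(t)=t_++\tau(-t)_+$ and $\tau\rho_\tau(-y)\le\rho_\tau(y)$, the vector $s$ is a partial coloring with error $O(\sqrt{d\log^3(2/\tau)/(\tau m)})$. Lemma~\ref{lem:iterate} gives the stated number of rows.

A step fails or exceeds its time bound with probability $O(1/m)$. The values of $m$ decrease geometrically and stay above a constant of our choice, so these probabilities sum to at most $0.05$.
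\end{proof}

\section{Balanced Graph Sparsification}\label{sec:graph}

A weighted directed graph is \emph{$\alpha$-balanced}, for $\alpha\ge1$, if the weight leaving any vertex set is at most $\alpha$ times the weight entering it. Its incidence matrix $B$ has a row $w(u,v)(e_u-e_v)$ for each edge $(u,v)$. The weight leaving a set $S$ is $\rho_0(B\one_S)$, so a sparsifier of $B$ for $\rho_0$ preserves all directed cuts. If the graph is strongly connected and $\alpha$-balanced, then $\|Bx\|_1\le(1+\alpha)\rho_0(Bx)$ for all $x$~\cite[Lemma 5.1]{LWYZ}.

\begin{corollary}\label{cor:graph}
The incidence matrix of a strongly connected $\alpha$-balanced graph on $n$ vertices has an $\eps$-sparsifier for $\rho_0$ with $O(\alpha n/\eps^2)$ rows. One with $O(\alpha n\log^3(2\alpha)/\eps^2)$ rows can be found in randomized polynomial time.
\end{corollary}
\begin{proof}
Take an $(\eps/4)$-sparsifier for $\rho_\tau$ with $\tau=1/(1+\alpha)\le1/2$. We have $(1-\tau^2)\rho_0(y)=\rho_\tau(y)-\tau\rho_\tau(-y)$. So at $y=Bx$ the error in $\rho_0$ is at most
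\[
\tfrac\eps3\big(\rho_\tau(y)+\tau\rho_\tau(-y)\big)\le\tfrac\eps3\big(\rho_0(y)+2\tau\|y\|_1\big)\le\eps\rho_0(y).\qedhere
\]
\end{proof}

The same proof gives $O(d\mu/\eps^2)$ rows for $\rho_0$ in the setting of~\cite{MMR,MO}.

\section{Conclusion}\label{sec:conc}
We have determined the optimal size of quantile sparsifiers and attained it in polynomial time for every fixed quantile. Three questions remain. Can the factor $\log^3(2/\tau)$ be removed from Theorem~\ref{thm:alg}(ii)? Can its running time, a polynomial of high degree, be brought close to that of Lewis weights sampling? What is the optimal size when $d$ is below the range of Theorem~\ref{thm:size}(ii)?

\appendix
\section{Additional Background}\label{app:back}

\begin{lemma}[see \cite{BLM}]\label{lem:conc}
\begin{enumerate}[label=(\alph*)]
\item If $X$ takes values in an interval of length $2$, then $\E e^{-\lambda(X-\E X)}\le e^{\lambda^2/2}$.
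\item If $F:\{\pm1\}^m\to\RR$ changes by at most $2$ when one sign is flipped, then $\Pr[F\le\E F-t]\le e^{-t^2/(2m)}$ for $t\ge0$.
\item If $F$ is $1$-Lipschitz and $g\sim N(0,I)$, then $\Pr[|F(g)-\E F(g)|>t]\le2e^{-t^2/2}$ for $t\ge0$.
\item For independent uniform signs, $\E|\sum_j\sigma_ja_j|\ge\|a\|_2/\sqrt2$. By induction and the triangle inequality in $\ell_2$, a $k$-linear form in $k$ independent sign vectors has mean absolute value at least $2^{-k/2}$ times the $\ell_2$ norm of its coefficients.
\end{enumerate}
\end{lemma}

\begin{lemma}[Hypercontractivity; see \cite{OD}]\label{lem:hyper}
For $f:\{\pm1\}^m\to\RR$, let $Tf(\sigma)=\E f(\sigma')$, where the signs $\sigma_i'$ are independent with means $\sigma_i/2$. Then $\|Tf\|_2\le\|f\|_{5/4}$, with norms taken under the uniform probability measure.
\end{lemma}

\begin{lemma}[\cite{Sid}]\label{lem:sidak}
The standard Gaussian measure of an intersection of origin-symmetric slabs is at least the product of their measures.
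\end{lemma}

\begin{lemma}[\cite{Rot}]\label{lem:rothvoss}
There are constants $c_1,c_2>0$ with the following property. Let $K\subseteq\RR^m$ be closed, convex and origin-symmetric, with standard Gaussian measure at least $e^{-c_1m}$. With probability $1-e^{-\Omega(m)}$, the point of $K\cap[-1,1]^m$ nearest to $g\sim N(0,I_m)$ has at least $c_2m$ entries equal to $\pm1$.
\end{lemma}

\begin{lemma}[Dual form of the $\pi/2$ theorem \cite{Nes}]\label{lem:groth}
For every positive semidefinite $G$ there is a diagonal $D\succeq G$ with $\tr D\le\frac\pi2\max_{\sigma\in\{\pm1\}^m}\sigma^\top G\sigma$. Semidefinite programming finds one in polynomial time if $\pi/2$ is replaced by $5/3$.
\end{lemma}

\section{Missing Proofs}\label{app:proofs}

\subsection{Proof of Theorem~\ref{thm:lewis}}\label{app:lewis}
Assume~\eqref{eq:lewis}. Then $\|x\|_2^2=\sum_i\ip{A_i}x^2/w_i\le\|x\|_2\|Ax\|_1$, so $\|x\|_2\le\|Ax\|_1$. Set
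\[
\eta=\frac\eps8,\qquad t=2\sqrt{\ln\frac{32d}{\tau\delta}},\qquad K=\frac{40t^2}{\eta^2\tau},\qquad\varsigma=\frac{\eta\tau}{2t}.
\]
For large $C$ we have $p_i\ge Kw_i$, and so $\|\wt A_k\|_2\le1/K$. Let $\Gamma$ be the measure $N(0,\varsigma^2I_d)$, and let $h_0(x)=\eta\tau\|Ax\|_1$.

\emph{The initial body.} Let $g\sim N(0,I_d)$. Each $g_i=\ip g{A_i}/w_i$ is standard normal, and
\[
\ip gx=\sum_ig_i\ip{A_i}x\le\Big(t+\sum_iw_i|g_i|\one[|g_i|>t]\Big)\|Ax\|_1 .
\]
The last sum has mean at most $de^{-t^2/2}$. If it is at most $t$, then $\varsigma g\in W(h_0)$. By Markov's inequality, $\Gamma(W(h_0))\ge1-de^{-t^2/2}$.

\emph{Adding one row.} Let $\Psi$ and $\varphi$ be the standard normal distribution function and density. Let $X=\eta+\sigma$ for a uniform sign $\sigma$. We claim that for $\beta\in\RR$ and $0\le\kappa\le\eta/(20t)$,
\begin{equation}\label{eq:psi}
\E\Psi(\beta+\kappa X)\ge\Psi(\beta)-\kappa^2e^{-t^2/4}.
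\end{equation}
Since $|X|\le2$ and $\E X^2\le2$, Taylor's theorem gives
\[
\E\Psi(\beta+\kappa X)-\Psi(\beta)\ge\kappa\eta\varphi(\beta)-\kappa^2\max_{|u-\beta|\le2\kappa}|u|\varphi(u).
\]
If $|\beta|\le2t$, the maximum is at most $3te^{4t\kappa}\varphi(\beta)\le6t\varphi(\beta)$, so the right side is non-negative. Otherwise $|u|\ge t$, and $|u|\varphi(u)\le e^{-u^2/4}\le e^{-t^2/4}$. This proves~\eqref{eq:psi}.

Now let $\kappa=\|a\|_2/\varsigma\le\eta/(20t)$, and condition $\Gamma$ on a line parallel to $a$. In standard units, an interval $[\alpha,\beta]$ has mass $\Psi(\beta)+\Psi(-\alpha)-1$. If this is the section of $W(h)$, then by Lemma~\ref{lem:line} the section of $W(h+Xr_a)$ has mass at least $\Psi(\beta+\kappa X)+\Psi(-\alpha+\tau\kappa X)-1$. Applying~\eqref{eq:psi} twice and averaging over lines gives
\begin{equation}\label{eq:step}
\E\Gamma(W(h+Xr_a))\ge\Gamma(W(h))-2\kappa^2e^{-t^2/4}.
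\end{equation}

\emph{Adding all rows.} The numbers $\kappa_k=\|\wt A_k\|_2/\varsigma$ satisfy $\kappa_k\le\eta/(20t)$ and $\E\sum_k\kappa_k^2\le d/(K\varsigma^2)=d/(10\tau)$. Let $h=h_0+\sum_k(\eta+\sigma_k)r_{\wt A_k}$ with independent signs $\sigma_k$. Using~\eqref{eq:step} for each $k$, we get $\E\Gamma(W(h))\ge1-(2d/\tau)e^{-t^2/4}=1-\delta/16$. A convex set that misses $0$ has measure at most $1/2$. So $h\ge0$ with probability at least $1-\delta/8$. The same holds for $-\sigma$. Hence, with probability at least $1-\delta/4$,
\begin{equation}\label{eq:offset}
\Big|\sum_k\sigma_k\rho_\tau(\ip{\wt A_k}x)\Big|\le\eta\rho_\tau(\wt Ax)+\eta\rho_\tau(Ax)\qquad\text{for all }x.
\end{equation}

\emph{Symmetrization.} Let $\wt A'$ be an independent copy of $\wt A$. Write $F,F_1,F_2$ for the losses of $A,\wt A,\wt A'$ at $x$. Apply~\eqref{eq:offset} to both samples with the same signs. Exchanging $\wt A_k$ and $\wt A'_k$ whenever $\sigma_k=-1$ preserves the joint distribution and the sum $F_1+F_2$. Therefore, with probability at least $1-\delta/2$,
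\begin{equation}\label{eq:ghost}
|F_1-F_2|\le\eta(F_1+F_2+2F)\qquad\text{for all }x.
\end{equation}
For fixed $x$, each term of $F_2$ lies between $0$ and $\|x\|_2/K\le F/(K\tau)$. So $F_2$ has mean $F$ and variance at most $F^2/(K\tau)$, and $|F_2-F|\le\eta F$ with probability at least $1/2$. Together with~\eqref{eq:ghost}, this inequality gives $|F_1-F|\le\frac{\eta(5+\eta)}{1-\eta}F\le\eps F$. Thus, given any $\wt A$ that fails at some $x$, \eqref{eq:ghost} fails with probability at least $1/2$. It follows that $\wt A$ fails with probability at most $\delta$.\qed

\subsection{Proof of Lemma~\ref{lem:width}}\label{app:width}
We may assume that the rows span $\RR^d$. Define the norm $\|v\|=\min\{\|\xi\|_1:v=\sum_i\xi_iA_i\}$, so that $\|A_i\|\le1$. Let
\[
\lambda=\sqrt{\frac{3d}{\tau m}},\qquad\Phi(h)=\int_{W(h)}e^{-\lambda\|v\|}\,dv .
\]
We first claim that, for a row $a$ of $A$ and a bounded random variable $X$,
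\begin{equation}\label{eq:drift}
\E e^{-\lambda X}\le1\quad\Longrightarrow\quad\E\Phi(h+Xr_a)\ge\Phi(h).
\end{equation}
We may assume $a\ne0$. Consider a line $u\mapsto v+ua$ that meets $W(h)$ in $[\alpha,\beta]$. Put $\varphi(u)=e^{-\lambda\|v+ua\|}$ and $k(u)=\varphi(\beta+u)+\tau\varphi(\alpha-\tau u)$. Since $\ln\varphi$ is $\lambda$-Lipschitz, $k(u)e^{\lambda u}$ is non-decreasing. By Lemma~\ref{lem:line}, the mass on the line changes by at least
\[
\int_0^Xk(u)\,du\ge k(0)\,\frac{1-e^{-\lambda X}}\lambda ,
\]
for either sign of $X$. Taking expectations and integrating over lines proves~\eqref{eq:drift}.

For $\sigma\in\{\pm1\}^m$, let $h_\sigma=\sum_i(\sigma_i+\lambda)r_{A_i}$ and $f(\sigma)=\Phi(h_\sigma)$. We have $f(\one)>0$, because $W(h_\one)$ contains the sum of the segments $[0,A_i]$. With $\sigma'$ as in Lemma~\ref{lem:hyper},
\[
h_{\sigma'}=\tfrac12h_\sigma+\sum_iX_ir_{A_i},\qquad X_i=\sigma_i'-\tfrac12\sigma_i+\tfrac12\lambda .
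\]
The $X_i$ are independent with mean $\lambda/2$, so $\E e^{-\lambda X_i}\le1$ by Lemma~\ref{lem:conc}(a). Applying~\eqref{eq:drift} once for each row gives
\[
Tf(\sigma)\ge\Phi(\tfrac12h_\sigma)=2^{-d}\int_{W(h_\sigma)}e^{-\lambda\|v\|/2}\,dv .
\]
In particular $Tf\ge2^{-d}f$. Let $G$ be the set of $\sigma$ for which $W(h_\sigma)$ contains a point of norm at most $3d/\lambda$. Outside $G$ we get $Tf\ge2^{-d}e^{3d/2}f\ge2f$. By Lemma~\ref{lem:hyper} and H\"older's inequality,
\[
\|Tf\|_2\le\|f\one_G\|_{5/4}+\|f\one_{G^c}\|_2\le\Pr[G]^{3/10}\,2^d\,\|Tf\|_2+\tfrac12\|Tf\|_2 .
\]
Hence $\Pr[G]\ge2^{-10(d+1)/3}\ge e^{-5d}$.

Let $\sigma\in G$, and take $\sum_i\xi_iA_i\in W(h_\sigma)$ with $\|\xi\|_1\le3d/\lambda$. If $u_i=\rho_\tau(\ip{A_i}x)$, then $|\ip{A_i}x|\le u_i/\tau$, and so
\[
\sum_i(\sigma_i+\lambda)u_i\ge\sum_i\xi_i\ip{A_i}x\ge-\frac1\tau\sum_i|\xi_i|u_i .
\]
The outer inequality is linear in $u$, so it holds on all of $\mathcal C(A)$. Thus $F(\sigma)=\sup_{u\in\mathcal T(A)}\ip{-\sigma}u$ is at most $\lambda m+3d/(\lambda\tau)=2\sqrt{3md/\tau}$ on $G$. Since $\Pr[G]\ge e^{-5d}$, Lemma~\ref{lem:conc}(b) gives $\E F\le2\sqrt{3md/\tau}+\sqrt{10md}\le7\sqrt{md/\tau}$.\qed

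\subsection{Proof of Lemma~\ref{lem:lp}}
The map $x\mapsto(\rho_\tau(\ip{A_i}x))_i$ is linear on each of finitely many polyhedral cones that cover $\RR^d$. So $\mathcal C(A)$ is finitely generated. Let $\eta=11200\sqrt{d/(\tau m)}$. For uniform $\sigma\in\{\pm1\}^m$, let $s$ solve the linear program
\[
\max\big\{\ip\sigma s:\ s\in[-1,1]^m,\ |\ip su|\le\eta\ip\one u\text{ for all }u\in\mathcal C(A)\big\}.
\]
Then $s$ satisfies~\eqref{eq:color}. By duality, the optimal value equals $\|\sigma-u+u'\|_1+\eta\|u+u'\|_1$ for some $u,u'\in\mathcal C(A)$. By complementary slackness, $\sigma_i=u_i-u_i'$ whenever $|s_i|<1$. The value is at most $m$, so at most $m/40$ indices have $u_i+u_i'>40/\eta$.

Suppose that fewer than $m/40$ entries of $s$ equal $\pm1$. Then there is a set $S$ with $|S|\ge0.95m$ and
\[
\sigma_S\in Q_S:=\frac{40}\eta\big(\mathcal T(A_S)-\mathcal T(A_S)\big).
\]
Fix any $S$ of this size. By Lemma~\ref{lem:width}, $\E\sup_{q\in Q_S}\ip{\sigma_S}q\le560\sqrt{md/\tau}/\eta=m/20$. Since $\|\sigma_S-q\|_1\ge|S|-\ip{\sigma_S}q$, the $\ell_1$ distance from $\sigma_S$ to $Q_S$ has mean at least $0.9m$. By Lemma~\ref{lem:conc}(b), it is zero with probability at most $e^{-0.4m}$. There are at most $(20e)^{m/20}\le e^{0.2m}$ sets $S$. So with probability at least $1-e^{-0.2m}>0$, at least $m/40$ entries of $s$ equal $\pm1$.\qed

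\subsection{Proof of Theorem~\ref{thm:size}(ii)}\label{app:lower}
Fix an integer $k\ge2$ with $2/(k-1)\le\beta$. Let $b=4^k(2k+7)$, $M=\lfloor(2b\eps)^{-2}\rfloor$ and $G=\lceil1/\tau\rceil$. Choose unit vectors $u_1,\dots,u_G\in\RR^r$, with $r=O(\log(2/\tau))$, whose pairwise inner products are at most $1/2$; normalized random sign vectors will do. Let $q=\lfloor(d-r-1)/k\rfloor$. For small $c_\beta$ we have $M\ge1$, $q\ge d/(2k)$ and $q^{k-1}\ge M$. Fix $J\subseteq[q]^{k-1}$ of size $M$.

For each $g\in[G]$ and $j=(j_1,\dots,j_k)\in[q]\times J$, the matrix has the row $(e_{j_1},\dots,e_{j_k},u_g,1)$, padded with zeros. Suppose that an $\eps$-sparsifier gives this row total weight $1+s_{g,j}$.

Fix $g_0\in[G]$. For any $x^1,\dots,x^k\in\{\pm1\}^q$, the column space contains the vector
\[
y_{g,j}=1+\frac12\sum_{l=1}^k(x^l_{j_l}-1)-2\big(1-\ip{u_g}{u_{g_0}}\big).
\]
Its positive part is $\prod_l(1+x^l_{j_l})/2$ if $g=g_0$, and $0$ otherwise. Also $y\ge-(k+3)$, so $\rho_\tau(y)\le(2k+7)qM$. Hence
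\[
\Big|\sum_{g,j}s_{g,j}\,\rho_\tau(y_{g,j})\Big|\le\eps(2k+7)qM .
\]
Write $\rho_\tau(t)=(1+\tau)t_+-\tau t$. Replace each $x^l$ by $\sigma_lx^l$, multiply the sum by $\sigma_1\cdots\sigma_k$, and average over $\sigma\in\{\pm1\}^k$. The affine part vanishes because $k\ge2$, and we get
\[
\Big|\sum_js_{g_0,j}\,x^1_{j_1}\cdots x^k_{j_k}\Big|\le2^k\eps(2k+7)qM .
\]
Let $Z_a\le M$ count the deleted rows with $g=g_0$ and $j_1=a$. These rows have $s_{g_0,j}=-1$. Choose $x^2,\dots,x^k$ at random, and then choose $x^1$ to maximize the left side. By Lemma~\ref{lem:conc}(d), its mean is at least $2^{-k}\sum_a\sqrt{Z_a}\ge2^{-k}\sum_aZ_a/\sqrt M$. Thus $\sum_aZ_a\le b\eps\sqrt M\,qM\le qM/2$. This holds for every $g_0$, so the sparsifier keeps at least $GqM/2=\Omega_k(d/(\tau\eps^2))$ rows.\qed

\subsection{Proof of Lemma~\ref{lem:color}}
In one run of $\textsc{Sample}$, the number of calls and the sum of all geometric variables have bounded expectation. Since $|H_{ij}|\le1$, these quantities also bound the bit length of each entry of an integer output, up to a constant factor. By Markov's inequality, with probability $1-O(1/m)$, step 1 takes polynomial time and step 3 is a convex quadratic program whose constraints have polynomial size.

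We have $\sum_ze^{-\lambda_z^2/2}\le e^{-C_0/2}\sum_zm\widehat P(z)\le e^{-C_0/2}m$. By Lemma~\ref{lem:sidak}, $K$ has Gaussian measure at least $\prod_z(1-2e^{-\lambda_z^2/2})\ge\exp(-4e^{-C_0/2}m)$. For large $C_0$, Lemma~\ref{lem:rothvoss} gives $\Omega(m)$ entries equal to $\pm1$.

Let $P(z)$ be the probability that $\textsc{Sample}$ returns $z$ at a uniform row. A non-zero integer vector $z$ has $\pi_z(i)=1$ for some $i$, so $\ln\frac1{mP(z)}\le\ell(z)$.

At most $m^2$ vectors have $P(z)\ge m^{-2}$. By Chebyshev's inequality, all of them have $\widehat P(z)\ge P(z)/2$, except with probability $4/m$. For the non-zero integer ones this gives $\lambda_z^2\lesssim\ell(z)$, and~\eqref{eq:test} follows from $s\in K$.

For the other vectors, condition on $K$. The map $g\mapsto s$ is odd and $1$-Lipschitz. By Lemma~\ref{lem:conc}(c), $|\ip sz|>\|z\|_2\sqrt{2\ln(m/P(z))}$ has probability at most $2P(z)/m$. These probabilities sum to at most $2/m$. Finally, $P(z)<m^{-2}$ implies $\ln\frac m{P(z)}\le3\ln\frac1{mP(z)}\le3\ell(z)$.\qed

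\subsection{Proof of Lemma~\ref{lem:merge}}
We need a bound on spanning trees; a sharp version is in~\cite{OT}. If every cut of a graph with $r$ vertices and edge weights $w_e\ge0$ has weight at least $\delta$, then
\begin{equation}\label{eq:trees}
\sum_{T\text{ spanning tree}}\ \prod_{e\in T}w_e\ge8^{-r}\delta^{r-1}.
\end{equation}
To see this, build a random tree in rounds. In each round, every current component independently picks an outgoing edge with probability proportional to its weight. So it picks $e$ with probability at most $w_e/\delta$. Add the picked edges one at a time, skipping those that close a cycle. The number of components at least halves in each round. Mark each tree edge with its round and with the side that picked it. Fewer than $r/2^{j-1}$ edges are added in round $j$ or later, so a given tree has at most $2^r\prod_{j\ge1}2^{r/2^{j-1}}=8^r$ possible markings. A marked tree determines the components in every round, so it occurs with probability at most $\prod_{e\in T}(w_e/\delta)$. The probabilities sum to $1$, which gives~\eqref{eq:trees}.

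Give the pair $\{a,b\}$ the weight $\int\pi_{z_a}\pi_{z_b}$. As in~\cite{BK}, start with the single group $[q]$, and split a group whenever it has a cut of weight less than $\delta$. There are fewer than $q$ splits, which proves the first assertion.

Fix a final group $I$. Let $x_1,\dots,x_r$ be its distinct vectors and $\nu_1,\dots,\nu_r$ their multiplicities. Under the weights $w_{bb'}=\nu_b\nu_{b'}\int\pi_{x_b}\pi_{x_{b'}}$, every cut of $[r]$ has weight at least $\delta$. With probability $2^{-r}\delta/4$, $\textsc{Sample}(i)$ performs step 4 with $Q=r$ and $2^{-k}=\delta$. Condition on this, and put $\epsilon_b=4^{-\nu_b}e^{-\ell(x_b)}$. Since $2^{-\nu}\ge\nu4^{-\nu}$, the root has label $(x_b,\nu_b)$ with probability at least $\epsilon_b\nu_b\pi_{x_b}(i)$.

Ignore the cap $Q$, which does not affect trees with $r$ nodes. For a node labeled $(x_b,\nu_b)$, the numbers of children with the various labels are independent Poisson variables. Their means sum to $\delta\nu_b\int\pi_{x_b}$, and the mean for the label $(x_{b'},\nu_{b'})$ is at least $\delta w_{bb'}\epsilon_{b'}$. So its children are exactly a prescribed set of labels $b'$, each occurring once, with probability at least $\exp(-\delta\nu_b\int\pi_{x_b})\prod_{b'}\delta w_{bb'}\epsilon_{b'}$.

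Different rooted spanning trees of $[r]$ give disjoint events, and each of them produces the output $z_I$. Summing over them and using~\eqref{eq:trees},
\[
\Pr[\textsc{Sample}(i)=z_I]\ge\frac{2^{-r}\delta}4\cdot8^{-r}\delta^{2(r-1)}\cdot\prod_b\epsilon_b\cdot\exp\Big(-\delta\sum_{a\in I}\int\pi_{z_a}\Big)\sum_{a\in I}\pi_{z_a}(i).
\]
By the Cauchy--Schwarz inequality, $\pi_{z_I}\le|I|\sum_{a\in I}\pi_{z_a}$. Hence
\[
\ell(z_I)\le\sum_{a\in I}\ell(z_a)+\delta\sum_{a\in I}\int\pi_{z_a}+O\Big(|I|\log\frac1\delta\Big).
\]
Summing over the groups completes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:local}}
\emph{Rounding.} Let $c^{(0)}=\hat c$. Given $c^{(l)}\in\ZZ^p$, let $J_l$ be the set of coordinates where it is odd. Let $\zeta^{(l)}$ have independent uniform signs on $J_l$ and zeros elsewhere, and define $c^{(l+1)}\in\ZZ^p$ by
\[
c^{(l)}=\zeta^{(l)}+2c^{(l+1)}.
\]
By induction, $c^{(l)}_j$ is an unbiased rounding of $2^{-l}\bar c_j$ to an adjacent integer. So its variance and its probability of being non-zero are both at most $\min\{2^{-l}|\bar c_j|,1\}$. A coordinate that reaches $0$ stays there, so almost surely $c^{(l)}=0$ for all large $l$. With $q_l=\sum_{l'\ge l}|J_{l'}|$, the definition of $\Lambda$ gives
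\begin{gather}
\E q_l\lesssim2^{-l/2}\Lambda,\label{eq:q}\\
\E\int\pi_{Hc^{(l)}}\le2\int\pi_{2^{-l}Hc}+2\E\|c^{(l)}-2^{-l}c\|_2^2\lesssim2^{-l/2}\Lambda .\label{eq:mass}
\end{gather}
Put $\eta_l=8^{-l}\gamma$ and $\delta_l=\eta_l^{13}$.

\emph{One level.} Condition on $c^{(l)}$. Apply Lemma~\ref{lem:merge} with parameter $\delta_l$ to the vectors $\zeta^{(l)}_jH^j$, $j\in J_l$. Their profiles are $(H^j)^2$, with $\int(H^j)^2\le1$, so the partition does not depend on the signs. Threshold each group sum at $\eta_l^3$, and call the resulting list $\mathcal B_l$. It has at most $|J_l|$ members and cost $O(|J_l|\log(1/\eta_l))$. By~\eqref{eq:H}, $\sum_{z\in\mathcal B_l}\int\pi_z\le|J_l|$.

Let $e_I$ be the part removed from the sum of group $I$, and let $e=\sum_Ie_I=H\zeta^{(l)}-\sum_{z\in\mathcal B_l}z$. Let $V_I=\sum_{j\in I}(H^j)^2$. At each row, the $e_I$ are independent and symmetric, with $|e_I|\le\eta_l^3$ and $\E e_I^2\le V_I$. Therefore
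\[
\E\int e^4\le\eta_l^6\sum_I\int V_I+3\sum_{I\ne I'}\int V_IV_{I'}\le(\eta_l^6+6\delta_l)|J_l| .
\]
So the set $X_l'=\{|e|>\eta_l\}$ satisfies $\E\mu(X'_l)\le2\eta_l^2\,\E|J_l|$.

\emph{Combining levels.} Define lists $\cZ_l$ by downward recursion, with $\cZ_l$ empty when $c^{(l)}=0$. Otherwise let $\mathcal L_l$ consist of $\mathcal B_l$ and the doubles of the members of $\cZ_{l+1}$. Apply Lemma~\ref{lem:merge} to $\mathcal L_l$ with parameter $\delta_l$, and threshold the group sums at $8\eta_l$ to obtain $\cZ_l$. Both lists have at most $q_l$ members. Let $\chi_l(i)$ count the members of $\cZ_l$ that are non-zero at $i$.

All non-zero entries in $\mathcal L_l$ exceed $\eta_l^3$ in absolute value, so each profile is at least $\eta_l^6$ on its support. Hence the intersections of supports, summed over pairs in different groups, have total measure at most $\eta_l^{-12}\delta_lq_l=\eta_lq_l$. Let $X_l''$ be the union of these intersections. Then $\mu(X_l'')\le\eta_lq_l$ and $\int\binom{\chi_l}2\le\eta_lq_l$. Let $X_l=\bigcup_{l'\ge l}(X'_{l'}\cup X''_{l'})$. Since $(1+\chi_l)^2\lesssim1+\binom{\chi_l}2$, \eqref{eq:q} gives
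\begin{equation}\label{eq:bad}
\E\int\one_{X_l}(1+\chi_l)^2\lesssim2^{-l/2}\gamma\Lambda .
\end{equation}

Outside $X_l$, at most one group sum is non-zero, so $\chi_l\le1$. We claim that there also
\[
\Big|Hc^{(l)}-\sum_{z\in\mathcal L_l}z\Big|\le4\eta_l\qquad\text{and}\qquad\Big|Hc^{(l)}-\sum_{z\in\cZ_l}z\Big|\le12\eta_l .
\]
By downward induction, the first error is at most $\eta_l+2\cdot12\eta_{l+1}=4\eta_l$. Thresholding the single non-zero group sum adds at most $8\eta_l$. This proves the claim.

In particular, at a row outside $X_l$ where $\chi_l=1$, we have $|Hc^{(l)}|>4\eta_l$. With~\eqref{eq:mass} and~\eqref{eq:bad}, this gives
\begin{equation}\label{eq:supp}
\E\int\chi_l\lesssim\eta_l^{-2}\,2^{-l/2}\Lambda .
\end{equation}

\emph{Cost.} Lemma~\ref{lem:merge} and the costs of the maps give
\[
\ell(\cZ_l)\le\ell(\cZ_{l+1})+\delta_l\int\chi_{l+1}+O\Big(q_l\log\frac1{\eta_l}\Big).
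\]
Summing over $l$ and using~\eqref{eq:q} and~\eqref{eq:supp}, we get $\E\ell(\cZ_0)\lesssim\sum_l2^{-l/2}(l+\log\frac1\gamma)\Lambda\lesssim\Lambda\log\frac1\gamma$. Since $12\gamma\le1$, the lemma holds with $\cZ=\cZ_0$ and $X=X_0$.\qed

\subsection{Proof of Theorem~\ref{thm:relu}}
We may assume that $\theta$ is dyadic. Let
\[
y=Hc,\qquad M=\|c\|_1+\int|y|,\qquad Y=\int y_++\theta M .
\]
For dyadic $R$, put $\gamma_R=\theta/R^4$ and $g_R=\ln(1/\gamma_R)$. Choose a dyadic $R_0\ge8$ with $R_0\lesssim\log(2/\theta)$ such that $g_R\le R/8$ for all $R\ge R_0$. Below, $t$ and $R\ge R_0$ are dyadic, and $h=t/R$. The vector $s$ is fixed, and expectations refer to the randomness in Lemma~\ref{lem:local}.

Apply Lemma~\ref{lem:local} to $c'=c/h$ and $\gamma_R$. Write $\Lambda_{t,R}=\Lambda(c',\gamma_R)$ and $\Delta_{t,R}=\Delta(c',\gamma_R)$, and let
\[
U_{t,R}=h\sum_{z\in\cZ}f_R(\lfloor z\rfloor).
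\]
For fixed $R$, summing geometric series for each entry of $c$ and $y$ gives
\begin{equation}\label{eq:sums}
\sum_th\,\mu\{y>t/2\}\le\frac{4Y}R,\qquad\sum_th\Delta_{t,R}\le2\gamma_RM,\qquad\sum_th\Lambda_{t,R}\lesssim g_RM .
\end{equation}
The factor $g_R$ comes from the scales $|c_j|\le h<|c_j|/\gamma_R$, each of which contributes $|c_j|$.

\emph{Approximation error.} We have $f_t(y)=hf_R(y/h)$ and $H\hat c'=y/h+\xi-b$, where $\xi=H(\hat c'-\bar c')$ and $b=H(c'-\bar c')$. Note that $\int b^2\le\Delta_{t,R}$. Outside $X$ we have $U_{t,R}=hf_R(H\hat c'+e)$ with $|e|\le2$. The function $f_R$ is $1$-Lipschitz and vanishes on $(-\infty,R]$, and $R\ge8$. So outside $X$,
\[
\frac{|U_{t,R}-f_t(y)|}h\le|b|+(|\xi|+2)\,\one[y>t/2]+|\xi|\,\one[|\xi|>R/4].
\]
On $X$ the left side is at most $R(1+\chi)$.

Each $\xi_i$ is a sum of independent centered terms bounded by $1$. By~\eqref{eq:H}, its variance $v_i$ satisfies $v_i\le1$ and $\int v\le\Lambda_{t,R}$. From $e^u\le1+u+u^2$ for $|u|\le1$, we get $\E\cosh\xi_i-1\le e^{v_i}-1\le2v_i$. Also $u^2\lesssim e^{-R/8}(\cosh u-1)$ for $|u|>R/4$. Hence $\E\,\xi_i^2\one[|\xi_i|>R/4]\lesssim e^{-R/8}v_i\le\gamma_Rv_i$. Altogether,
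\[
\E\int(U_{t,R}-f_t(y))^2\lesssim h^2\big(\Delta_{t,R}+\mu\{y>t/2\}+R^2\gamma_R\Lambda_{t,R}\big).
\]
Since $R^2\gamma_Rg_R\le\theta/R$, \eqref{eq:sums} gives
\begin{equation}\label{eq:approx}
\sum_t\frac1h\E\int(U_{t,R}-f_t(y))^2\lesssim\frac YR .
\end{equation}

\emph{Chaining.} Let $V_{t,R_0}=U_{t,R_0}$, and let $V_{t,R}=U_{t,R}-U_{t,R/2}$ for $R>R_0$. By~\eqref{eq:approx}, $U_{t,R}\to f_t(y)$ in mean square as $R\to\infty$, for each $t$. Since $y_+=\sum_tf_t(y)$,
\begin{equation}\label{eq:chain}
|\ip s{y_+}|\le\sum_R\sum_t\E|\ip s{V_{t,R}}| .
\end{equation}
Put $a_{R_0}=R_0$ and $a_R=1/R$ for $R>R_0$. We have $\sum_th^{-1}\int f_t(y)^2\le R\sum_tt\,\mu\{y>t\}\le2RY$. Together with~\eqref{eq:approx}, this gives
\begin{equation}\label{eq:V}
\sum_t\frac1h\E\int V_{t,R}^2\lesssim a_RY .
\end{equation}

The vector $V_{t,R}/h$ is the sum of a list of integer vectors with entries in $[-R,R]$. These are the vectors $f_R(\lfloor z\rfloor)$ and, if $R>R_0$, the vectors $-2f_{R/2}(\lfloor z'\rfloor)$ from the previous accuracy. Their profiles are the indicators of their supports. Let $\bar\Lambda_{t,R}=\Lambda_{t,R}+\Lambda_{t,R/2}$, omitting the second term if $R=R_0$. By Lemma~\ref{lem:local}, in expectation the list has $O(\bar\Lambda_{t,R})$ members, cost $O(g_R\bar\Lambda_{t,R})$, and profiles of total integral $O(\gamma_R^{-2}\bar\Lambda_{t,R})$.

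Apply Lemma~\ref{lem:merge} to this list with $\delta=\gamma_R^2$. The group sums $z_I$ are integer vectors that add up to $V_{t,R}/h$. If the list has $q$ members, then $\sum_{I\ne I'}\int|z_Iz_{I'}|\le2R^2\gamma_R^2q$. Therefore
\[
\E\sum_I\ell(z_I)\lesssim g_R\bar\Lambda_{t,R},\qquad\E\sum_I\int z_I^2\lesssim\frac1{h^2}\E\int V_{t,R}^2+R^2\gamma_R^2\bar\Lambda_{t,R}.
\]
Apply~\eqref{eq:test} to each $z_I$, noting that $\|z_I\|_2^2=L\int z_I^2$. The Cauchy--Schwarz inequality, \eqref{eq:sums} and~\eqref{eq:V} give
\[
\sum_t\E|\ip s{V_{t,R}}|\lesssim\sqrt L\,\Big(\sum_th\E\sum_I\int z_I^2\Big)^{1/2}\Big(\sum_th\E\sum_I\ell(z_I)\Big)^{1/2}\lesssim g_R\sqrt{a_RLYM}.
\]
Since $g_R=g_{R_0}+4\ln(R/R_0)$ and $g_{R_0}\le R_0$, we have $\sum_Rg_R\sqrt{a_R}\lesssim R_0^{3/2}$. Also $M\le Y/\theta$. So~\eqref{eq:chain} yields
\[
|\ip s{y_+}|\lesssim\sqrt{\frac{\log^3(2/\theta)}{\theta L}}\cdot LY ,
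\]
and $LY=\|y_+\|_1+\theta\|y\|_1+\theta L\|c\|_1$.\qed

\end{document}
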